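\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbf X}\newcommand{\Y}{\mathbf Y}\newcommand{\A}{\mathbf A}
\newcommand{\RR}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\I}{\mathbf I}
\newcommand{\PP}{\mathbf P}\newcommand{\M}{\mathbf M}\newcommand{\B}{\mathbf B}
\newcommand{\G}{\mathbf G}\newcommand{\V}{\mathbf V}\newcommand{\HH}{\mathbf H}
\newcommand{\h}{\mathbf h}\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\Cond}{{\bf (C0)}}\newcommand{\CondTwo}{{\bf (C1)}}
\DeclareMathOperator{\E}{\mathbb E}\DeclareMathOperator{\Pb}{\mathbb P}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

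\begin{document}

\title[The mobility edge]{The mobility edge of Wigner matrices with fewer than four moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Heavy tails, mobility edge, localization and delocalization, local law, Poisson and GOE statistics}

\begin{abstract}
Let $\X$ be an $n\times n$ symmetric matrix with i.i.d.\ symmetric entries whose density decays like $|x|^{-1-\alpha}$. For $1<\alpha<4$ we describe the spectrum between the bulk and the largest eigenvalues. Above $n^{2/(1+\alpha)}$ the local statistics are Poisson and every eigenvector has exactly two large coordinates. Polynomially below this level the statistics are those of the GOE and the eigenvectors are delocalized, with an exponent that we compute. In particular, for entries of finite variance the eigenvalues outside the support of the semicircle law are Poisson if $\alpha>3$ and GOE if $\alpha<3$. For every $0<\alpha<1$ we prove that L\'evy matrices have exactly one positive mobility edge, as predicted by Tarquini, Biroli and Tarzia. This was known only for $\alpha$ close to $0$ or $1$.
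\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\X=[X_{jk}]_{j,k=1}^n$ be a real symmetric matrix whose entries on and above the diagonal are i.i.d. We do not normalize $\X$. Write $\lambda_1\le\dots\le\lambda_n$ for its eigenvalues, $u_1,\dots,u_n$ for orthonormal eigenvectors, and $N_I$ for the number of eigenvalues in an interval $I$.

For centered entries of unit variance, Wigner's semicircle law places all but $o(n)$ eigenvalues in $[-2\sqrt n,2\sqrt n]$. For light tails, Erd\H os, Schlein and Yau \cite{ESY} proved this law on short scales and deduced that eigenvectors are delocalized. G\"otze, Naumov and Tikhomirov \cite{GNT} studied how many moments such results need. They obtained rigidity in the bulk from $4+\delta$ moments and delocalization of all eigenvectors from eight. In their simulations, heavier tails push eigenvalues out of the support and create eigenvectors with large coordinates. Our aim is to find where in the spectrum delocalization turns into localization. This point is called the \emph{mobility edge}.

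Suppose that $\Pb(|X_{11}|>x)$ decays like $x^{-\alpha}$ with $1<\alpha<4$. The two ends of the spectrum are understood. The largest eigenvalues have order $n^{2/\alpha}$ and form a Poisson process \cite{So,ABP}, and their eigenvectors live on two coordinates \cite{BP}. In the bulk, eigenvectors are delocalized and the statistics are GOE. This is due to Aggarwal \cite{Ag} for $\alpha>2$, and to Aggarwal, Lopatto and Yau \cite{ALY} for $\alpha<2$, where the bulk has width $n^{1/\alpha}$; see also \cite{BG}. To our knowledge the transition between these regimes has not been located. For $1<\alpha<2$, Cizeau and Bouchaud \cite{CB} expected it inside the bulk, Tarquini, Biroli and Tarzia \cite{TBT} argued against this, and a perturbative calculation of Monthus \cite{Mo} put it at a power of $n$ beyond the bulk.

We say that the conditions $\Cond$ hold if $X_{11}$ is symmetric and has, outside a bounded interval, a density $f$ with
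$$
\lim_{|x|\to\infty}|x|^{1+\alpha}f(x)=\varkappa\in(0,\infty),\qquad 1<\alpha<4,
$$
and if $\E X_{11}^2=1$ when $\alpha>2$. By symmetry we consider positive energies only. Throughout Sections \ref{s:law}--\ref{s:goe}, $E=E_n$ is a sequence such that, for some fixed $\eps_0>0$,
\begin{equation}\label{eq:range}
E=o(n^{2/\alpha}),\qquad E\ge n^{1/\alpha+\eps_0}\ \text{ if }\alpha\le2,\qquad E\ge(2+\eps_0)\sqrt n\ \text{ if }\alpha>2 .
\end{equation}
For $\alpha\le2$ put $y:=E$ and $\omega:=1$. For $\alpha>2$ define $y>\sqrt n$ by $E=y+n/y$ and put $\omega:=1-n/y^2$. Let
$$
\rho:=\frac{\varkappa n^2}{\omega\,y^{1+\alpha}}\asymp\frac{n^2}{E^{1+\alpha}},\qquad \Xi:=\sum_{k=1}^n\delta_{\rho(\lambda_k-E)} .
$$
A deterministic sequence of points or intervals is \emph{near} $E$ if it lies within distance $o(E)$ of $E$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. The first result says that $\rho$ is the density of eigenvalues, almost down to their spacing.

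\begin{theorem}\label{th:law}
Assume $\Cond$ and \eqref{eq:range}. Let $I$ be an interval near $E$ with $\rho|I|\ge\log^2n$. Then for every $\eps>0$ we have $\big|N_I-\rho|I|\big|\le\eps\rho|I|$ w.o.p.
\end{theorem}

The phase is decided by whether the spacing $1/\rho$ is larger or smaller than a typical entry of $\X$.

\begin{theorem}\label{th:loc}
Assume $\Cond$, \eqref{eq:range} and $\rho\to0$.

\noindent (i) $\Xi$ converges in distribution to the Poisson process of intensity one.

\noindent (ii) Fix $L,\eps>0$. With probability tending to one, for every $k$ with $\rho|\lambda_k-E|\le L$ there are $i\ne j$ such that
$$
\Big|\frac{|X_{ij}|}{y}-1\Big|+\Big|u_k(i)^2-\frac\omega2\Big|+\Big|u_k(j)^2-\frac\omega2\Big|+\max_{l\ne i,j}|u_k(l)|\le\eps .
$$
\end{theorem}

If $E/\sqrt n\to\infty$, then $\omega\to1$ and the two coordinates carry all the mass. For the other phase let
$$
\nu:=\max\Big(2,\frac{\alpha}{\alpha-1}\Big).
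$$

\begin{theorem}\label{th:deloc}
Assume $\Cond$, \eqref{eq:range} and $\rho\ge1$. Let $I$ be an interval near $E$ with $\rho|I|\ge1$, and let $\eps>0$.

\noindent (i) W.o.p., every eigenvector with $\lambda_k\in I$ satisfies
$$
\|u_k\|_\infty^2\le\min\big(\rho^{-2}\log^{12}n,\ n^{\eps}\rho^{-\nu}\big).
$$
(ii) Apart from an expected number $o(\rho|I|)$ of exceptions, each of these eigenvectors has $\sum_{j\in T}u_k(j)^2\ge\omega-\eps$ for some set $T$ of at most $n^\eps\rho^\nu$ coordinates.
\end{theorem}

\begin{theorem}\label{th:goe}
Assume $\Cond$, \eqref{eq:range} and $\rho\ge n^{\eps}$ for some $\eps>0$. Then $\Xi$ converges in distribution to $\mathrm{Sine}_1$, the bulk limit of the GOE with intensity one.
\end{theorem}

Thus for $1<\alpha<3$ the mobility edge lies at $n^{2/(1+\alpha)}$, far outside the bulk. For $3<\alpha<4$ it lies at the edge of the semicircle. Taking $E=x\sqrt n$, so that $\rho\asymp n^{(3-\alpha)/2}$, we see that the \emph{third} moment governs the outliers.

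\begin{corollary}
Assume $\Cond$ with $\alpha>2$, and fix $x>2$. If $\alpha>3$, the local statistics of $n^{-1/2}\X$ at $x$ are Poisson and the eigenvectors have two coordinates of order one. If $\alpha<3$, the local statistics at $x$ are GOE, and a typical eigenvector there has $\|u\|_\infty^2=n^{\alpha-3+o(1)}$.
\end{corollary}

The picture is that of the Rosenzweig--Porter model. Each entry of size about $y$ creates a level near $E$, and ordinary entries couple these levels. For a diagonal matrix plus a small Wigner matrix, the extended but non-ergodic phase was predicted in \cite{KKCA} and proved in \cite{SW}; see also \cite{CEH}. The exponent $\nu$ agrees with the prediction of \cite{BT} for the heavy-tailed version of that model. Here the levels and the couplings come from the same i.i.d.\ entries, and they interact through the bulk.

We turn to $0<\alpha<1$, where the transition takes place inside the bulk. Let the entries be symmetric $\alpha$-stable with $\Pb(|X_{11}|>x)\sim x^{-\alpha}$, and let $E>0$ now be a fixed energy for the L\'evy matrix $n^{-1/\alpha}\X$. Put $\gamma:=\alpha/2$ and $\beta:=\pi\gamma$. Let $w\ne0$, with $|\arg w|\le\beta/2$, and $\ell$ be given by
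\begin{equation}\label{eq:w}
w=\frac{\Gamma(1-\gamma)}{\Gamma(\gamma)}\int_0^\infty v^{\gamma-1}e^{iEv-wv^\gamma}dv,\qquad
\ell=\frac1\pi\int_0^\infty v^{\alpha-1}e^{iEv-wv^\gamma}dv,
\end{equation}
and set
\begin{equation}\label{eq:Lambda}
\Lambda(E):=\gamma\,\Gamma(\tfrac12-\gamma)^2\Big(\sin\beta\,\re\ell+\sqrt{(\re\ell)^2+\cos^2\beta\,(\im\ell)^2}\Big).
\end{equation}
Following \cite{CB}, it was predicted in \cite{TBT} that there is a single positive mobility edge, at $\Lambda(E)=1$. Aggarwal, Bordenave and Lopatto \cite{ABL} call this function $\lambda(E,\alpha)$. In their notation the solution of \eqref{eq:w} is $w=\Gamma(1-\gamma)(a(E)e^{-i\beta/2}+b(E)e^{i\beta/2})$. They prove delocalization wherever $\Lambda>1$, and localization beyond the largest root of $\Lambda=1$. These terms mean that the imaginary part of a diagonal resolvent entry at $E+i\eta$ stays positive, or tends to zero, as $n\to\infty$ and then $\eta\to0$. They show that the root is unique for $\alpha$ sufficiently close to $0$ or $1$, and leave the other cases open.

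\begin{theorem}\label{th:unique}
For every $\alpha\in(0,1)$ there is $E_{\rm mob}>0$ such that $\Lambda>1$ on $(0,E_{\rm mob})$, $\Lambda<1$ on $(E_{\rm mob},\infty)$, and $\Lambda'(E_{\rm mob})<0$. Consequently, in the sense of \cite{ABL}, the L\'evy matrix is delocalized for $0<|E|<E_{\rm mob}$ and localized for $|E|>E_{\rm mob}$.
\end{theorem}

We do not treat $\alpha=1$. Nor do we identify the local statistics in the window $c\le\rho\le n^{o(1)}$, which contains the case $\alpha=3$, $E\asymp\sqrt n$.

Theorems \ref{th:law}--\ref{th:deloc} rest on one change of variables, from a large entry to the eigenvalue that it creates. It is an exact form of Wegner's averaging \cite{We}, used for perturbations without a sign as in \cite{Kl}. It gives the local law through a bounded size-bias coupling, in the spirit of \cite{GG}. It also gives a closed inequality for $\ell^q$ norms of eigenvectors, by fractional moments as in \cite{AM}. Theorem \ref{th:goe} uses moment matching \cite{TV} and the theorem of Landon, Sosoe and Yau \cite{LSY}. Our window holds a vanishing fraction of the spectrum, so we first have to separate it from the rest.

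\subsection{Notations}
Constants $C,c>0$ do not depend on $n$, and $O_P,o_P$ refer to bounds in probability. Our sequences of energies and intervals are arbitrary, so all estimates are uniform over them. We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|\cdot\|_q$ for the $\ell^q$ norm and its operator norm. Restrictions to a set $S$ of indices are $u_S$ and $\M_{SS}$.

The letter $e$ denotes a set $\{i,j\}$ of one or two indices. Put $X_e:=X_{ij}$, and let $\Delta_e$ have ones in positions $(i,j),(j,i)$ and zeros elsewhere. For a unit eigenvector $u$ with eigenvalue $\lambda$ put $\partial_e\lambda:=\langle u,\Delta_eu\rangle$. Let $\X^{e,x}$ be $\X$ with $X_e$ replaced by $x$. Let $\X^{(e)}$ be $\X$ without the rows and columns in $e$, and let $\h$ be the block with columns in $e$ and rows outside $e$. The resolvents of $\X,\X^{(e)}$ are $\RR(z)=(\X-z)^{-1}$ and $\RR^{(e)}(z)$. The $|e|\times|e|$ matrix
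$$
\Z(z):=z-(\X^{e,0})_{ee}+\h^T\RR^{(e)}(z)\h
$$
does not depend on $X_e$. Schur's formula gives
\begin{equation}\label{eq:schur}
\frac{\det(\X^{e,x}-z)}{\det(\X^{(e)}-z)}=\det(x\Delta_e-\Z(z)),\qquad \big((\X^{e,x}-z)^{-1}\big)_{ee}=(x\Delta_e-\Z(z))^{-1}.
\end{equation}
If $(\lambda,u)$ is an eigenpair of $\X^{e,x}$ and $\lambda$ is not an eigenvalue of $\X^{(e)}$, then
\begin{equation}\label{eq:vec}
(x\Delta_e-\Z(\lambda))u_e=0,\qquad \|u_e\|^2+\|\RR^{(e)}(\lambda)\h u_e\|^2=1 .
\end{equation}

\section{The local law outside the bulk}\label{s:law}

This section proves Theorem \ref{th:law} under weaker conditions, which we need later. We say that $\CondTwo$ hold if the $X_e$ are independent and symmetric, with laws that may depend on $e$ and $n$, and if the following are true uniformly in $e$. On $|x|\ge x_0$ there are densities $f_e$ with $c\le|x|^{1+\alpha}f_e(x)\le C$. We have $|x|^{1+\alpha}f_e(x)\to\varkappa$ as $\min(n,|x|)\to\infty$. For $\alpha>2$ the variances tend to one.

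Fix $c_0\in(0,1/10)$ with $(1-3c_0)E\ge2\sqrt n$ for large $n$, and put $J:=[(1-c_0)E,(1+c_0)E]$. Fix $\delta>0$ so small that $Q:=En^{-\delta}$ satisfies $nQ^{-\alpha}\le n^{-2\delta}$. Note that $\rho E\to\infty$ and $\rho E\le Cn^{1-2\delta}$. If $\alpha>2$, put $q:=2$. Otherwise let $q\in(1,\alpha)$ be any number so close to $\alpha$ that $n^{1/q}\le Q$.

Write $\X=\Y+\A$, where $\A$ keeps the entries of modulus greater than $Q$. View $\A$ as a weighted graph, and let $S$ be the set of its nonzero rows. A component with two vertices is a \emph{dimer}. Let $\Omega_0$ be the event that all components have at most $K$ vertices, that $\|\Y\|\le(1-2c_0)E$, and, if $\alpha\le2$, that $\|\Y\|_q\le En^{-\delta/2}$. If $\X$ has these properties, so do its principal submatrices. Let $\RR_\Y$ be the resolvent of $\Y$. The next lemma is proved in Appendix \ref{a:trunc}.

\begin{lemma}\label{l:trunc}
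Assume $\CondTwo$. For every $D$ there are $K$ and an event $\Omega\subset\Omega_0$ with $\Pb(\Omega^c)\le n^{-D}$ for large $n$, on which $|S|\le n^{1-\delta}$ and the following holds. For $\lambda$ near $E$ and every set $S'=S\cup\{j\}$,
$$
\|y\,\RR_\Y(\lambda)_{S'S'}+\I\|=o(1),\qquad \|\omega y^2(\RR_\Y(\lambda)^2)_{S'S'}-\I\|=o(1),
$$
with deterministic error terms.
\end{lemma}

We always take $D\ge10$. Let $\Omega$ hold, and let $(\lambda,u)$ be an eigenpair with $\lambda$ near $E$. Then $u=-\RR_\Y(\lambda)\A u$, and $\A u=(\lambda-\Y)u$ is supported on $S$ and has norm $O(E)$. The lemma gives $u_{S'}=\A u/y+o(1)$ and $\|\A u\|^2=(1+o(1))\omega y^2$. Hence
\begin{equation}\label{eq:mass}
\|u_S\|^2=\omega+o(1),\qquad\|(\A-y)u_S\|=o(E),\qquad\max_{j\notin S}|u(j)|=o(1).
\end{equation}
For fixed $\theta>0$ put $W_\theta(x):=y^{-1}|x|\one[|x|>\theta E]$. The entries of $\A$ below $\theta E$ form a matrix of norm at most $K\theta E$. So for each union $U\subset S$ of components,
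\begin{equation}\label{eq:weights}
\|u_U\|^2\le\sum_{e\subset U}W_\theta(X_e)|\partial_e\lambda|+C\theta+o(1),\qquad\text{while}\qquad
\sum_{e\text{ a dimer}}|\partial_e\lambda|\le\|u_S\|^2 .
\end{equation}
The second inequality also holds outside $\Omega$. We shall often use that $W_\theta f_e\le C_\theta\rho/n^2$.

Let $\mathcal R_e(\lambda)$ be the set of real $x$ for which $\lambda$ is an eigenvalue of $\X^{e,x}$. By \eqref{eq:schur} it has at most two elements for almost every $\lambda$.

\begin{lemma}\label{l:KR}
If $F\ge0$ vanishes for $|X_e|<x_0$, then
$$
\E\sum_k|\partial_e\lambda_k|\,F(\X,\lambda_k)=\int\E\sum_{x\in\mathcal R_e(\lambda)}f_e(x)F(\X^{e,x},\lambda)\,d\lambda .
$$
\end{lemma}

\begin{proof}
Fix the other entries and label the eigenvalues of $\X^{e,x}$ analytically in $x$. Outside a discrete set of $x$, the eigenprojection $\PP$ of a branch satisfies $\PP\Delta_e\PP=\lambda_k'(x)\PP$. Thus $\lambda_k'=\partial_e\lambda_k$. A nonconstant branch is simple, because $\Delta_e$ has at most one eigenvalue of each sign. Change variables from $x$ to $\lambda_k(x)$ on each nonconstant branch.
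\end{proof}

\begin{lemma}\label{l:weg}
For $I\subset J$ we have $\E N_I\one[\Omega_0]\le C\rho|I|$, and the same holds for principal submatrices. Outside an event of probability $Cn^{1-D}$,
\begin{equation}\label{eq:crude}
N_I\le C(\rho|I|+\log^2n)\qquad\text{for all intervals }I\subset J .
\end{equation}
\end{lemma}

\begin{proof}
On $\Omega_0$ an eigenpair with $\lambda\in J$ has $\langle u,\A u\rangle\ge c_0E$. With $\theta=c_0/(2K)$ this gives $\sum_eW_\theta(X_e)|\partial_e\lambda|\ge c_0/2$. In particular such eigenvalues are almost surely simple. Lemma \ref{l:KR} with $F=W_\theta(X_e)\one[\lambda\in I]$, summed over $e$, proves the first claim.

Changing $X_e$ changes $N_I$ by at most $2$. Multiplying $F$ by $\one[N_I\ge k]$, we therefore get
$$
k\Pb(N_I\ge k,\Omega_0)\le C\rho|I|\Pb(N_I\ge k-2).
$$
If $\rho|I|\le\log^2n$ and $k\ge2C\log^2n$, then $\Pb(N_I\ge k)\le\frac12\Pb(N_I\ge k-2)+n^{-D}$. Iterate $\lceil\log^2n\rceil$ times, and cover $J$ by at most $n$ such intervals.
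\end{proof}

Call a two-element set $e$ \emph{regular at} $\lambda$ if $e\cap S=\emptyset$ and $\|y\RR(\lambda)_{ee}+\I\|\le\eps_n$, where $\eps_n\to0$ sufficiently slowly. In this case \eqref{eq:schur} gives
\begin{equation}\label{eq:reg}
\Z(\lambda)=y(\I+o(1)),\qquad\mathcal R_e(\lambda)=\{x_+,x_-\},\qquad x_\pm=\pm y(1+o(1)),
\end{equation}
and $e$ is a dimer of $\X^{e,x_\pm}$.

\begin{lemma}\label{l:reg}
Let $\Omega$ hold, let $\lambda$ be near $E$, and suppose that
\begin{equation}\label{eq:sum}
\sum_{\lambda_k\in J}|\lambda_k-\lambda|^{-1}\le\rho\log^2n .
\end{equation}
Then all but $o(n^2)$ pairs are regular at $\lambda$.
\end{lemma}

\begin{proof}
The matrix $\RR-\RR_\Y$ has rank at most $|S|$. Its trace norm is thus bounded by the sum of the $|S|$ largest singular values of $\RR$ and of $\RR_\Y$. This is at most $\rho\log^2n+C|S|/E=o(n/E)$. With Lemma \ref{l:trunc} we get $\sum_j|y\RR_{jj}+1|=o(n)$ and $\sum_{i,j}|y\RR_{ij}|^2=o(n^2)$.
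\end{proof}

\begin{proof}[Proof of Theorem \ref{th:law} under $\CondTwo$]
Let $\Omega'$ be the part of $\Omega$ where \eqref{eq:crude} holds, and put $\bar N:=\rho|I|$. On $\Omega'$,
$$
\int_I\sum_{\lambda_k\in J}\min(|\lambda_k-\lambda|^{-1},n^5)\,d\lambda\le C\bar N\log n .
$$
So \eqref{eq:sum} holds outside a subset of $I$ of measure $o(|I|)$. Lemma \ref{l:reg} and \eqref{eq:reg} then give
\begin{equation}\label{eq:total}
\int_I\sum_e\sum_{x\in\mathcal R_e(\lambda)}W_\theta(x)f_e(x)\,d\lambda=(1+o(1))\,\omega\bar N\qquad\text{on }\Omega' .
\end{equation}
The regular pairs supply all but $o(\bar N)$ of this. Off $\Omega'$ the left side is at most $C_\theta\bar N$.

Apply Lemma \ref{l:KR} with $F=W_\theta(X_e)\one[\lambda\in I,\,N_I\ge k]$. By \eqref{eq:mass}, the first bound in \eqref{eq:weights}, and \eqref{eq:total},
$$
(1-C\theta-o(1))\,k\Pb(N_I\ge k,\Omega')\le\bar N\Pb(N_I\ge k-2)+C_\theta\bar Nn^{1-D}.
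$$
Now use $F=\one[e\text{ is a dimer},\ \lambda\in I,\ N_I\le k]$ and the second bound in \eqref{eq:weights}:
$$(1-o(1))\,\bar N\Pb(N_I\le k-2,\Omega')\le k\Pb(N_I\le k)+Ckn^{1-D}.
$$
Take $\theta$ small in terms of $\eps$. For $|k-\bar N|\ge\eps\bar N/2$, moving $k$ two units away from $\bar N$ multiplies the tail probability by at most $1-c\eps$, up to an error $O(n^{1-D})$. We can take at least $c\eps\log^2n$ such steps, and $D$ is arbitrary.
\end{proof}

\section{Localization of eigenvectors and Poisson statistics}

Here we assume $\Cond$ and prove Theorem \ref{th:loc}. By \eqref{eq:vec}, the mass that an eigenvector keeps on $e$ is determined by $\RR^{(e)}\h$. The following estimate holds in both phases.

\begin{lemma}\label{l:key}
Let $\lambda$ be near $E$, and let $\PP$ be the spectral projection of $\X^{(e)}$ for $[\lambda-c_0E/4,\lambda+c_0E/4]$. Then
\begin{gather}
\|\RR^{(e)}(\lambda)\PP\h\|^2=O_P\big(\rho^2(1+\rho)^{\frac{2-q}{q-1}}\big),\label{eq:near}\\
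\h^T\RR^{(e)}(\lambda)^2(\I-\PP)\h=(\omega^{-1}-1)\I+o_P(1).\label{eq:far}
\end{gather}
\end{lemma}

\begin{proof}
Let $M:=\lceil\log n\rceil$. For $0\le m\le M$ let $J_m$ be the interval with center $E$ and radius $c_0E(1+m/M)/2$. Define
$$
\Theta_m:=\sup\frac1{\rho|I|}\E\,\one[\Omega_0]\sum_{\lambda_k\in I}\|u_k\|_q^q .
$$
The supremum is over intervals $I\subset J_m$ and principal submatrices with at most $2m+2$ rows deleted, and $\Omega_0,\lambda_k,u_k$ refer to the submatrix. Lemma \ref{l:weg} gives $\Theta_m\le Cn$, and $\Theta_m\le C$ if $q=2$.

Take such a submatrix, a point $\lambda\in J_m$, and an independent column $h$. Let $\PP'$ be the spectral projection for $J_m$. For $r\in2^{\mathbb Z}$ let $\PP_r$ be its part with $r/2<\rho|\lambda_k-\lambda|\le r$. Since $h$ has symmetric entries and $q\le2$, we have $\E_h|\langle u,h\rangle|^q\le C\|u\|_q^q$. Hence $\E\one[\Omega_0]\|\PP_rh\|^q\le Cr\Theta_m$. Also $\Pb(\PP_r\ne0,\Omega_0)\le C\min(1,r)$. For $0<p<1$, H\"older's inequality yields
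\begin{equation}\label{eq:frac}
\E\one[\Omega_0]\|\RR(\lambda)\PP'h\|^p\le C\sum_r\Big(\frac\rho r\Big)^p(r\Theta_m)^{\frac pq}\min(1,r)^{1-\frac pq}\le C\rho^p\Theta_m^{p/q}.
\end{equation}
The series converges because $p<1<q$. This proves \eqref{eq:near} for $q=2$.

Let $q<2$. We claim that for a small fixed $\theta$, every eigenpair with $\lambda\in J$ satisfies, on $\Omega_0$,
\begin{equation}\label{eq:lq}
\|u\|_q^q\le C\sum_{e:\,u_e\ne0}W_\theta(X_e)|\partial_e\lambda|\,\|u_e\|^{q-2}.
\end{equation}
Split the indices into components $U$ of $\A$, singletons included. Those with $\|(\Y u)_U\|>\lambda\|u_U\|/2$ carry a fraction $o(1)$ of $\|u\|_q^q$, since $\|\Y\|_q=o(E)$. On any other component, the equation $\A u=\lambda u-\Y u$ gives $\langle u_U,\A u_U\rangle\ge\lambda\|u_U\|^2/2$. So some $e\subset U$ has $|X_e||\partial_e\lambda|\ge\lambda\|u_U\|^2/(2K^2)$. If $u_U\ne0$, this forces $|X_e|\ge\lambda/(2K^2)$. Since $\|u_U\|_q^q\le K\|u_U\|^2\|u_e\|^{q-2}$, we obtain \eqref{eq:lq}.

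Put $p:=2-q$. By \eqref{eq:vec}, $\|u_e\|^{-p}\le1+\|\RR^{(e)}(\lambda)\h\|^p$, and the right side does not depend on $X_e$. Insert \eqref{eq:lq} into Lemma \ref{l:KR} and apply \eqref{eq:frac} to the smaller submatrix, which inherits $\Omega_0$. For $\lambda\in J_m$, the spectrum outside $J_{m+1}$ contributes at most $C(M/E)^p\E\|\h\|^p\le C(Mn^{1/q}/E)^p=o(1)$. Therefore
$$
\Theta_m\le C\big(1+\rho^p\Theta_{m+1}^{p/q}\big).
$$
The numbers $t_m:=\log\big(1+\Theta_m(1+\rho)^{-pq/(q-p)}\big)$ satisfy $t_m\le C+(p/q)t_{m+1}$ and $t_M\le C\log n$. As $p<q$, we get $t_0\le C$. Now \eqref{eq:near} follows from \eqref{eq:frac} with $m=0$.

If $\alpha\le2$ or $E/\sqrt n\to\infty$, then \eqref{eq:far} holds because $\|\h\|=o_P(E)$ and $\omega\to1$. By passing to subsequences, it remains to treat $E=O(\sqrt n)$. Then $\M:=\RR^{(e)}(\lambda)^2(\I-\PP)$ has norm $O(1/n)$. Truncation of the entries of $\h$ at a large constant and Chebyshev's inequality give $\h^T\M\h=(\Tr\M)\I+o_P(1)$. By interlacing and Lemma \ref{l:trunc}, on $\Omega$,
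$$
\Tr\M=\Tr\RR_\Y(\lambda)^2+o(1)=\frac n{\omega y^2}+o(1)=\omega^{-1}-1+o(1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Fix $e=\{1,2\}$ and $t\in\R$, and put $\lambda:=E+t/\rho$. By Lemma \ref{l:weg}, with probability $1-o(1)$ there is no eigenvalue within $1/(\rho\log n)$ of $\lambda$. The other eigenvalues contribute $O_P(\rho\log n)$ to the sum in \eqref{eq:sum}. Lemma \ref{l:reg} and exchangeability show that $e$ is regular at $\lambda$ with probability $1-o(1)$.

Let $0\le\varphi\in C_c^1(\R)$, and let $F(\X,\lambda)\in[0,1]$ be invariant under permutations of the indices. We claim that
\begin{equation}\label{eq:palm}
\E\sum_k\varphi(\rho(\lambda_k-E))F(\X,\lambda_k)=\frac12\sum_\pm\int\varphi(t)\E F(\X^{e,x_\pm},\lambda)\one[e\text{ regular at }\lambda]\,dt+o(1).
\end{equation}
For the upper bound, insert the weight $\omega^{-1}\sum_{e'}W_\theta(X_{e'})|\partial_{e'}\lambda_k|$, which is at least $1-C\theta-o(1)$ on $\Omega$. Apply Lemma \ref{l:KR} and \eqref{eq:reg}. Singletons and irregular pairs contribute $o(1)$ for fixed $\theta$, and we then let $\theta\to0$. For the lower bound use the weight $\omega^{-1}\sum_{e'\text{ a dimer}}|\partial_{e'}\lambda_k|$, which is at most $1+o(1)$ on $\Omega$. In both cases $\Omega^c$ contributes $O(n^{1-D})$.

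We now compare the spectra of $\X^{e,x_\pm}$ and $\X$. Let $z=E+\zeta/\rho$, with $\zeta$ in a compact subset of the upper half-plane. Then $|s-\lambda|\le C|s-z|$ for all real $s$, and $|z-\lambda|=o(E)$. Since $\rho\to0$, Lemma \ref{l:key} gives, uniformly in $\zeta$,
$$
\Z(z)-\Z(\lambda)=(z-\lambda)\big(\I+\h^T\RR^{(e)}(\lambda)\RR^{(e)}(z)\h\big)=(z-\lambda)(\omega^{-1}\I+o_P(1)).
$$
The symmetric matrix $x_\pm\Delta_e-\Z(\lambda)$ has eigenvalues $0$ and $-2y(1+o(1))$, while $X_e\Delta_e-\Z(\lambda)=-y(\I+o(1))$. By \eqref{eq:schur},
$$
\frac{\det(\X^{e,x_\pm}-z)}{\det(\X-z)}=\frac{2(z-\lambda)}{\omega y}(1+o_P(1)).
$$
Let $\Xi_\pm$ be the rescaled spectrum of $\X^{e,x_\pm}$, and let $\xi$ be the distribution function of $\Xi_\pm-\Xi-\delta_t$. By interlacing, $|\xi|\le2$. The logarithmic derivative of the last display gives $\int\xi(s)(s-\zeta)^{-2}ds=o_P(1)$. A bounded real function for which all these integrals vanish is constant. Weak-$*$ compactness therefore gives $\int\varphi'\xi=o_P(1)$, that is,
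$$
\Xi_\pm(\varphi)=\Xi(\varphi)+\varphi(t)+o_P(1).
$$
Put $\mathcal L(\tau):=\E e^{-\tau\Xi(\varphi)}$ and take $F=e^{-\tau\Xi(\varphi)}$ in \eqref{eq:palm}. Uniformly in $\tau\in[0,1]$,
$$
-\mathcal L'(\tau)=\mathcal L(\tau)\int\varphi e^{-\tau\varphi}\,dt+o(1).
$$
Hence $\mathcal L(1)\to\exp(-\int(1-e^{-\varphi})\,dt)$, which proves (i).

By \eqref{eq:vec}, \eqref{eq:reg} and Lemma \ref{l:key}, the eigenvector of $\X^{e,x_\pm}$ at $\lambda$ has $u(1)^2=\omega/2+o_P(1)$ and $u(2)^2=\omega/2+o_P(1)$. Apply \eqref{eq:palm} with $F$ the indicator that no pair $i\ne j$ makes the first three terms in (ii) small. The expected number of such eigenvalues in the window tends to zero. The last term in (ii) is then small by \eqref{eq:mass}.
\end{proof}

\section{Delocalization of eigenvectors}

For Theorem \ref{th:deloc} we need a lower bound for the projection of a column. When $\alpha<2$, the bound improves as the projection becomes more spread out.

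\begin{lemma}\label{l:proj}
Let $h$ have independent entries as in $\CondTwo$. Let $\PP$ be a deterministic orthogonal projection of rank $r\ge\log^5n$ whose diagonal entries are at most $b\le1$. Then $\|\PP h\|^2\ge c\,r\,b^{1-2/\alpha}$ w.o.p.
\end{lemma}

\begin{proof}
Put $x:=x_0b^{-1/\alpha}$ and $T:=\{j:x\le|h_j|\le2x\}$, so that $\Pb(j\in T)\asymp b$. Let $p_j$ be the columns of $\PP$, and let $\M:=\sum_{j\in T}p_jp_j^T$. Each summand has norm at most $b$. Chernoff's bound gives $\Tr\M\ge crb$ w.o.p., and Lemma \ref{l:conc}(ii) gives $\|\M\|\le b\log^2n$ w.o.p.

Condition on all $|h_j|$ and on the signs outside $T$. As a function of the remaining signs, $\|\PP h\|$ is convex and $2x\|\M\|^{1/2}$-Lipschitz, and its mean square is at least $x^2\Tr\M$. By Lemma \ref{l:conc}(iii), $\|\PP h\|^2\ge x^2\Tr\M/4$ outside probability $C\exp(-cr/\log^2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:deloc}]
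(i) Put $\eta:=\rho^{-1}\log^6n$. We may assume $\eta\le1$, since otherwise the claim is trivial. For $\lambda$ near $E$, let $\PP$ and $\PP^{(j)}$ be the spectral projections of $\X$ and $\X^{(j)}$ for $[\lambda-\eta,\lambda+\eta]$. By \eqref{eq:schur} with $e=\{j\}$,
$$
\PP_{jj}\le2\eta\im\RR_{jj}(\lambda+i\eta)\le\frac{2\eta}{\im\Z(\lambda+i\eta)}\le\frac{4\eta^2}{\|\PP^{(j)}\h\|^2}.
$$
By Theorem \ref{th:law}, the rank of $\PP^{(j)}$ is at least $\log^6n$ w.o.p. Suppose that the diagonal entries of all $\PP^{(j)}$ are at most $b$ w.o.p. Lemma \ref{l:proj} then shows that those of $\PP$ are at most $\eta^2b^{2/\alpha-1}$ w.o.p.

The choice $b=1$ gives the bound $\eta^2$. If $\alpha<2$, start with $b=1$ for submatrices with a fixed number $m$ of rows deleted, and restore the rows one at a time. The resulting power of $\eta$ is $2\sum_{l<m}(2/\alpha-1)^l$, which tends to $\alpha/(\alpha-1)$. Finally, cover $I$ by at most $n$ intervals of length $\eta$.

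(ii) Work on $\Omega$, and let $\lambda_k\in I$. Let $U$ be the union of the components in $S$ on which $u_k$ has squared norm at most $b:=Kn^{-\eps}\rho^{-\nu}$. The set $T:=S\setminus U$ has at most $n^\eps\rho^\nu$ elements. If its mass is less than $\omega-\eps$, then \eqref{eq:mass} and \eqref{eq:weights} give, for small $\theta$,
$$
\sum_eW_\theta(X_e)|\partial_e\lambda_k|\,\one[\|(u_k)_e\|^2\le b]\ge\eps/2 .
$$
By Lemma \ref{l:KR} and \eqref{eq:vec}, the expected number of such $k$ is at most
$$
C\rho|I|\sup_{\lambda\in I,\,e}\Pb\big(1+\|\RR^{(e)}(\lambda)\h\|^2\ge1/b\big).
$$
Lemma \ref{l:key} gives $\|\RR^{(e)}(\lambda)\h\|^2=O_P(\rho^{q/(q-1)})$. Since $\rho\le n$ and $q/(q-1)$ can be taken arbitrarily close to $\nu$, the supremum tends to zero.
\end{proof}

\section{GOE statistics}\label{s:goe}

In this section $\rho\ge n^\eps$. Put $T:=\rho^{1/10}$ and $t:=T/\rho^2$. Let $\G$ be an independent GOE matrix with $\E G_{jk}^2=1+\delta_{jk}$. Theorem \ref{th:goe} follows at once from the next two lemmas.

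\begin{lemma}
Assume $\Cond$. There is a matrix $\X'$ satisfying $\CondTwo$ such that, for $0\le\varphi\in C_c^2(\R)$, the values of $\E e^{-\Xi(\varphi)}$ for $\X$ and for $\X'+\sqrt t\,\G$ differ by $o(1)$.
\end{lemma}

\begin{proof}
Fix $m$ with $\rho^{-m/2}\le n^{-3}$. Let $\mu$ be the law of $X_{11}$, and let $g_t$ be the centered Gaussian law of variance $t$. Choose a function $r_+$ supported in $[x_0,x_0+1]$ such that $(\delta_0+tr_+)*g_t$ has the same moments of orders $0,\dots,m-1$ as $\delta_0$. This prescribes $m$ moments of $r_+$, each of size $O(1)$, so $r_+$ can be taken bounded uniformly in $t$. Put $r_-(s):=r_+(-s)$, $r_0:=(r_++r_-)/2$, and
$$
\mu'(ds):=\mu(ds)+t\Big(\int r_{\operatorname{sgn}x}(s-x)\,\mu(dx)\Big)ds .
$$
The inner integral vanishes for $|s|<x_0$ and is $O(f(s))$ elsewhere. So $\mu'$ is a symmetric probability law for large $n$. Taylor's formula at each point $x$ gives
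\begin{equation}\label{eq:match}
\Big|\int\Phi\,d(\mu'*g_t)-\int\Phi\,d\mu\Big|\le C\|\Phi^{(m)}\|_\infty .
\end{equation}
Give $\X'$ independent entries of law $\mu'$, with $2t$ in place of $t$ on the diagonal. Pass from $\X$ to $\X'+\sqrt t\,\G$ one entry at a time. The matrix $\X'$ and all intermediate matrices satisfy $\CondTwo$.

With $\kappa:=\rho^{-1/10}$ and $z_s:=E+(s+i\kappa)/\rho$, define
$$
\Phi:=\exp\Big(-\frac1{\pi\rho}\int\varphi(s)\im\Tr\RR(z_s)\,ds\Big)\in[0,1].
$$
Convolution with the Poisson kernel of width $\kappa$ changes $\varphi(s)$ by at most $C\kappa/(1+s^2)$. By \eqref{eq:crude} and $n\le E^2$, this gives $\Phi=e^{-\Xi(\varphi)}+o_P(1)$.

Consider the step that replaces $X_e$. Let $\PP$ be the spectral projection of $\X^{(e)}$ for the interval of radius $\rho^{-1}\log^6n$ around $E$. Then $\h^T\PP\h\ge\I$ w.o.p. Indeed, Theorem \ref{th:law} and Lemma \ref{l:proj} with $b=1$ show that each column of $\PP\h$ has distance at least $2$ from the span of the other column, if there is one. On this event, which does not involve $X_e$, we have $\im\Z(z_s)\ge c\kappa\rho\log^{-12}n$ for $s$ in the support of $\varphi$. By \eqref{eq:schur}, $\|\RR(z_s)_{ee}\|\le\rho^{-4/5}$ for \emph{every} value $x$ of $X_e$. Since $\|(\RR^2)_{ee}\|\le\|\RR_{ee}\|/\im z_s$, for $l\ge1$ we have
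$$
\rho^{-1}|\partial_x^l\Tr\RR|=\rho^{-1}l!\,\big|\Tr(\Delta_e\RR_{ee})^{l-1}\Delta_e(\RR^2)_{ee}\big|\le C_l\rho^{-l/2}.
$$
Hence $\sup_x|\partial_x^m\Phi|\le Cn^{-3}$. By \eqref{eq:match}, each of the at most $n^2$ steps changes $\E\Phi$ by $O(n^{-3})$.
\end{proof}

\begin{lemma}
If $\X'$ satisfies $\CondTwo$, the process $\Xi$ of $\X'+\sqrt t\,\G$ converges to $\mathrm{Sine}_1$.
\end{lemma}

\begin{proof}
Condition on $\X'$. We may assume \eqref{eq:crude}, and also the conclusion of Theorem \ref{th:law}, with error $o(1)$, for all intervals within $2E/\log n$ of $E$. By orthogonal invariance, $\Xi$ has the law of the spectrum of $\HH:=\V+\sqrt T\,\G$. Here $\V$ is diagonal, with entries $v_k=\rho(\lambda_k(\X')-E)$.

We first find the part of $\V$ that the perturbation moves to the origin. For $|a|\le\rho E/\log n$ put $b(a):=\sum_{|v_k-a|>\rho}(v_k-a)^{-1}$. By \eqref{eq:crude} and $n\le E^2$,
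\begin{equation}\label{eq:out}
|b(a)|\le C(\log n+E/\rho),\qquad\sum_{|v_k-a|>\rho}(v_k-a)^{-2}\le C_1/\rho .
\end{equation}
So $a-Tb(a)$ changes sign, and its jumps are $O(T\rho^{-1}\log^2n)$. Choose $a$ with $|a-Tb|\le1$, where $b:=b(a)$. Call $k$ inner if $|v_k-a|\le\rho$, and outer otherwise. Then
$$
\HH=\begin{pmatrix}\HH_{\rm in}&\sqrt T\,\B\\ \sqrt T\,\B^T&\HH_{\rm out}\end{pmatrix}
$$
with independent blocks $\HH_{\rm in},\HH_{\rm out},\B$.

We control $\HH_{\rm out}$ along a characteristic, as in \cite{SW}. Realize it as $\V_{\rm out}+\G_T$, where $\G_s$ is a symmetric matrix Brownian motion. Put $\eta:=\rho^{1/3}$ and $z_s:=a-sb+i\eta$. Let $\RR_s$ be the resolvent of $\V_{\rm out}+\G_s$ at $z_s$, and let $m_s:=\Tr\RR_s$. It\^o's formula reads
$$
dm_s=\big((m_s-b)\Tr\RR_s^2+\Tr\RR_s^3\big)ds-\Tr\RR_s^2\,d\G_s .
$$
By \eqref{eq:out}, $|m_0-b|\le C_1\eta/\rho$. Stop the process when $|m_s-b|$ reaches $2C_1\eta/\rho$. Until then $\Tr|\RR_s|^2=\eta^{-1}\im m_s\le2C_1/\rho$. Up to time $T$ the drift therefore contributes $O(T\rho^{-4/3})$, and the martingale contributes $O_P(T^{1/2}\rho^{-5/6})$. Both are $o_P(\eta/\rho)$, so with probability $1-o(1)$ the process is not stopped.

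On this event the spectrum of $\HH_{\rm out}$ is at distance at least $c\sqrt\rho$ from $z_T$, while $|z_T|\le2\eta$. Hence the resolvent of $\HH_{\rm out}$ satisfies $\Tr|\RR_{\rm out}(z)|^2\le C/\rho$ for $|z|\le2\eta$. It follows that the real number $a_*:=T\Tr\RR_{\rm out}(0)$ equals $a+O(1)$. Condition on such an $\HH_{\rm out}$.

Let $\mu_j$ be the eigenvalues of $\HH_{\rm in}-a_*$. By Lemma \ref{l:LSY} with $L=\rho$, they converge to $\mathrm{Sine}_1$. Moreover, their expected number in a unit interval within $\rho^{9/10}/3$ of the origin is $O(1)$. There are $O(\rho)$ of them, so
\begin{equation}\label{eq:in}
\sum_j|\mu_j-i|^{-1}=O_P(\rho^{1/10}),\qquad\sum_j|\mu_j-i|^{-2}=O_P(1).
\end{equation}
Schur's formula gives
$$
\det(\HH-z)=\det(\HH_{\rm out}-z)\det(\HH_{\rm in}-a_*-z-\M(z)),\qquad\M(z):=T\B\RR_{\rm out}(z)\B^T-a_* .
$$
In the eigenbasis of $\HH_{\rm in}$, the matrix $\B$ still has independent standard Gaussian entries. For bounded $z$, each entry of $\M(z)$ is thus a Gaussian polynomial of degree two with $L^2$ norm $O(T\rho^{-1/2})$. Its higher norms have the same order. By Cauchy's formula and a union bound, with probability $1-o(1)$ all entries are at most $\rho^{-1/3}$ on any fixed disc.

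Let $\M'$ have entries $\M_{jk}(\mu_j-z)^{-1/2}(\mu_k-z)^{-1/2}$. By \eqref{eq:in}, its trace and Hilbert--Schmidt norm are $o_P(1)$, locally uniformly in the upper half-plane. Thus $\det(\I-\M')=1+o_P(1)$. Logarithmic differentiation gives
$$
\im\Tr(\HH-z)^{-1}=\sum_j\im(\mu_j-z)^{-1}+o_P(1).
$$
The functions $(1+s^2)\im(s-z)^{-1}$ span a dense subspace of $C(\R\cup\{\infty\})$. With the second bound in \eqref{eq:in}, this shows that $\Xi(\varphi)=\sum_j\varphi(\mu_j)+o_P(1)$ for every $\varphi\in C_c(\R)$.
\end{proof}

\section{Uniqueness of the mobility edge for $\alpha<1$}

This section proves Theorem \ref{th:unique}. It is independent of Sections \ref{s:law}--\ref{s:goe} and has its own notation:
$$
p:=1/\gamma>2,\qquad s:=\sin\beta,\qquad c:=\cos\beta,\qquad t:=\tan(\beta/2).
$$
We show that $\Lambda'(E)<0$ whenever $\Lambda(E)\le1$. The main point is that $\Lambda'$ can be expressed through the Laplace transform of a positive measure.

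For $w\ne0$ with $|\arg w|\le\beta/2$, there is a real stable variable $\Sigma$ with $\E e^{iv\Sigma}=e^{-wv^\gamma}$ for $v>0$. With $U:=E+\Sigma$ and $0<a<1$,
\begin{equation}\label{eq:mom}
\int_0^\infty v^{a-1}e^{iEv-wv^\gamma}dv=\Gamma(a)\E(-iU)^{-a}.
\end{equation}
In particular $|\arg\ell|\le\beta<\pi/2$. So the right side of the equation for $w$ has a $w$-derivative with negative real part throughout the convex sector, and $w$ is unique.

Define
$$
g(x):=\int_0^\infty e^{-xr-r^p}dr,\qquad k(x):=-\frac{xg'(x)}{g(x)},\qquad\phi(x):=\E e^{-xW},
$$
where $\Pb(W>r)=e^{-r^p}$. Since $xg=1-\phi$, the function $g$ has no zeros with $\re x>0$. Put $x=x_1+ix_2:=we^{i\beta/2}E^{-\gamma}$ and $\theta:=\arg x\in[0,\beta]$. Rotating the contours in \eqref{eq:w} to $v=ir^p/E$ gives
\begin{equation}\label{eq:curve}
\frac x{g(x)}=\frac{\Gamma(1-\gamma)}{\Gamma(1+\gamma)}e^{i\beta}E^{-\alpha},\qquad\ell=\frac{\Gamma(\gamma)}{\pi\Gamma(1-\gamma)}\,k(x).
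\end{equation}
Thus $|\arg k|\le\beta$, and $\arg g=-\delta$ with $\delta:=\beta-\theta$. Since $|g|\le1$, the function $x(E)$ is locally bounded. It is continuous by uniqueness, and smooth because $1+k\ne0$. Differentiating \eqref{eq:curve}, we get
\begin{equation}\label{eq:dk}
\frac{dk}{dE}=-\frac\alpha E\,\frac{xk'(x)}{1+k(x)}.
\end{equation}
Formula \eqref{eq:Lambda} becomes
$$
\Lambda=\frac{\Lambda_0}{1+s}\Big(s\re k+\sqrt{(\re k)^2+c^2(\im k)^2}\Big)\ge\Lambda_0\re k,\qquad
\Lambda_0:=\frac{1+s}c\,\frac{\Gamma(1+\gamma)\Gamma(\frac12-\gamma)}{\Gamma(1-\gamma)\Gamma(\frac12+\gamma)}.
$$
Let $\Psi=\Gamma'/\Gamma$. The function $\Psi(z+\frac12)-\Psi(z)$ is convex and equals $\log4$ at $z=\frac12$. So the last quotient has logarithmic derivative at least $\log16$ in $\gamma$, and
\begin{equation}\label{eq:L0}
\Lambda_0\ge16^\gamma(1+s)/c .
\end{equation}

\begin{lemma}\label{l:x2}
We have $\Lambda(0+)=\Lambda_0$ and $\Lambda(\infty)=0$. If $\Lambda(E)\le1$, then $x_2<1$. If in addition $\gamma>1/4$, then $x_2<0.83$.
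\end{lemma}

\begin{proof}
Put
$$
m:=\E W=\Gamma(1+\gamma)>0.885,\qquad u:=mx_1,\qquad\psi:=(1+u/p)^p-1,\qquad h:=u/\psi\le1 .
$$
The density of $W$ divided by the gamma density of shape $p$ and mean $m$ is log-concave. Their difference therefore has the sign pattern $-,+,-$, and $W$ is smaller in the convex order. Hence $\phi(x_1)\le1/(1+\psi)$. By Chebyshev's association inequality,
$$
x_1\E We^{-x_1W}\le u\,\phi(x_1)\le h\,(1-\phi(x_1)).
$$
The number $1-\phi(x)=xg(x)$ has argument $\theta-\delta$, real part at least $1-\phi(x_1)$, and imaginary part at most $x_2\E We^{-x_1W}$. So $\tan(\theta-\delta)\le h\tan\theta$. Since $\tan(\theta+\delta)+\tan(\theta-\delta)\ge2\tan\theta$,
\begin{equation}\label{eq:theta}
\tan\theta\le\frac{\tan\beta}{2-h}.
\end{equation}
From $1-k=-x\phi'(x)/(1-\phi(x))$ we also get
\begin{equation}\label{eq:1k}
|1-k|\le h\,\frac{\cos(\theta-\delta)}{\cos\theta}\le h(1+\tan\theta\tan\delta)\le h(1+t^2).
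\end{equation}
As $E\to\infty$, \eqref{eq:curve} gives $x\to0$ and $k\to0$. As $E\to0$ it gives $x_1\to\infty$, so $h\to0$ and $k\to1$. This proves the first claim. From now on let $\Lambda(E)\le1$.

\emph{The case $\gamma\le1/4$.} Here $m>0.9$, $t<0.42$ and $1/h\ge1+3u/8+u^2/16$. Suppose that $x_2\ge1$. By \eqref{eq:theta}, $u\ge0.9(2-h)\cot\beta$, and $\cot\beta\ge1$. We obtain in turn $u\ge0.9$, $h\le0.721$, $u\ge1.15$ and $h\le2/3$. Hence $u\ge1.2\cot\beta=0.6(1-t^2)/t$, and
\begin{equation}\label{eq:hlow}
\frac1h\ge\frac{0.0225}{t^2}+\frac{0.225}t+0.955-0.225t .
\end{equation}
The function $\log\frac{1+s}c=2\operatorname{artanh}t$ is convex in $\gamma$, so it is at most $4\gamma\log(1+\sqrt2)$. As $\log2>0.78\log(1+\sqrt2)$, \eqref{eq:L0} gives $\log\Lambda_0\ge3.56\operatorname{artanh}t\ge4\operatorname{artanh}t'$, where $t':=0.89t$. Thus
$$
|1-k|\ge1-1/\Lambda_0\ge4t'/(1+t')^2 .
$$
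With \eqref{eq:1k} this yields
\begin{equation}\label{eq:hup}
\frac1h\le\frac{0.281}t+0.5+0.504t+0.5t^2+0.223t^3 .
\end{equation}
The right side of \eqref{eq:hlow} minus that of \eqref{eq:hup} is decreasing on $(0,0.42]$ and exceeds $0.03$ at $t=0.42$. This is a contradiction.

\emph{The case $\gamma>1/4$.} By \eqref{eq:mom} and the Cauchy--Schwarz inequality,
$$
\pi\re\ell=c\,\Gamma(\alpha)\E|U|^{-\alpha}\ge c\,\Gamma(\alpha)|w|^2/\Gamma(1-\gamma)^2 .
$$
By \eqref{eq:curve}, $w^2=(1-\phi(x))\Gamma(1-\gamma)/\Gamma(1+\gamma)$. The duplication and reflection formulas now give
$$
1\ge\Lambda\ge H\,|1-\phi(x)|\ge\frac{H\psi}{1+\psi},\qquad H:=\frac{1+s}c\cdot\frac{4^\gamma\sqrt\pi}{2\,\Gamma(\frac12+\gamma)\Gamma(1-\gamma)}.
$$
The last factor increases with $\gamma$, because $\Psi(1)-\Psi(\frac12)=\log4$, and it exceeds $0.83$ at $\gamma=1/4$. So $H\ge0.83(1+s)/c>2$. It follows that $1/\psi\ge H-1>1$ and $u\le1$. From $\psi\ge u+u^2/4$ we get $1/u-1/\psi\ge1/5$. By \eqref{eq:theta},
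$$
x_2\le\frac{\tan\beta}{m(2/u-1/\psi)}\le\frac{\tan\beta}{m(H-0.6)}\le\frac s{0.885\,(0.83(1+s)-0.6c)}<0.83 .
$$
The last inequality follows from $0.532s+0.6c\le(0.532^2+0.6^2)^{1/2}<0.83$.
\end{proof}

\begin{lemma}\label{l:arg}
Let $\Lambda(E)\le1$, and let $z=x_1+iz_2$ with $0\le z_2\le x_2$. Put $\Theta:=1.44$ if $\gamma\le1/4$, and $\Theta:=1.56$ otherwise. Then
$$
-\frac{x_2}{\sqrt2}\le\arg g(z)\le0,\qquad|g'(z)|\ge|g'(x_1)|\cos x_2,\qquad-\Theta\le\arg\big(k'(z)g(z)^2\big)\le0 .
$$
\end{lemma}

\begin{proof}
Let $F$ be the Laplace transform of a positive measure on $[0,\infty)$ whose normalized second moment is at most $M^2$, where $x_2M<\pi/2$. Tilting by $e^{-x_1r}$ lowers this moment. The function $\cos\min(\sqrt v,\pi)$ is convex in $v$, so Jensen's inequality gives
\begin{equation}\label{eq:F}
\re F(z)\ge F(x_1)\cos(x_2M),\qquad\text{and hence}\qquad|\arg F(z)|\le x_2M .
\end{equation}
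Let $g_j:=\int_0^\infty r^je^{-r^p}dr=\Gamma(1+(j+1)\gamma)/(j+1)$. For $\gamma\le1/4$ we have $g_2/g_0\le1/(3\cdot0.885)$ and $g_3/g_1\le1/(2\cdot0.885)$. On $[1/4,1/2]$ these ratios increase, to $1/2$ and $1$. Apply \eqref{eq:F} to $g$ and to $-g'$. Also $\im g(z)\le0$, because $e^{-x_1r-r^p}$ is decreasing. This proves the first two claims.

Integration by parts gives $k(z)g(z)=\int_0^\infty(1-pr^p)e^{-zr-r^p}dr$. Dividing by $g$ and differentiating, we find
$$
k'(z)g(z)^2=\frac p2\int_0^\infty\!\!\int_0^\infty(r-r')(r^p-r'^p)\,e^{-r^p-r'^p}e^{-z(r+r')}\,dr\,dr' .
$$
The weight is nonnegative. Let $\langle\cdot\rangle$ denote the average with respect to it at $z=0$, and put $\sigma:=r+r'$. Expanding $k'g^2=zg'^2-(g'+zg'')g$ to second order at $0$ gives
$$
\langle\sigma^2\rangle=3g_3/g_1+g_2/g_0 .
$$
This is at most $2.072$ for $\gamma\le1/4$, and at most $3.5$ in general. Lemma \ref{l:x2} and \eqref{eq:F} give $|\arg(k'g^2)|\le\Theta$.

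It remains to find the sign of the argument. If the weight is multiplied by $\sigma$, then by homogeneity $R:=r^p+r'^p$ has the gamma law of shape $1+4\gamma$. As $\sigma\le2(R/2)^\gamma$,
$$
\langle\sigma^3\rangle/\langle\sigma\rangle\le4\big((1+4\gamma)/2\big)^{2\gamma}\le6 .
$$
Tilting by $e^{-x_1\sigma}$ lowers this ratio. Since $\sin v\ge v-v^3/6$ for $v\ge0$ and $z_2<1$, we get $\langle e^{-x_1\sigma}\sin(z_2\sigma)\rangle\ge0$. That is, $\im(k'g^2)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Let $\Lambda(E)\le1$. By Lemma \ref{l:arg}, $\arg k'\in[-\Theta,\sqrt2]\subset(-\pi/2,\pi/2)$ on the segment from $x_1$ to $x$. Integrating along it gives $\im k(x)\ge0$, so $0\le\arg k\le\beta$. Also $|k|\le1/(c\Lambda_0)\le1$, whence $0\le\arg(1+k)\le\beta/2$.

The gradient of $\Lambda$ as a function of $k$ has an argument $\vartheta\ge0$ with
$$
\vartheta\le\tan\vartheta\le\frac{c^2\im k}{(1+s)\re k}\le\frac{sc}{1+s}.
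$$
By \eqref{eq:dk}, $-\Lambda'(E)$ has the sign of $\cos\chi$, where
$$
\chi:=\beta+\delta+\arg(k'g^2)-\arg(1+k)-\vartheta .
$$
We show that $|\chi|<\pi/2$.

From below, $\chi\ge-\Theta+\beta/2-sc/(1+s)$. If $\gamma\le1/4$, use $sc/(1+s)\le\beta/(1+\beta)\le\beta/2+0.09$ to get $\chi\ge-1.53$. If $\gamma>1/4$, then $sc/(1+s)<0.3<\beta/2$, and $\chi\ge-1.56$.

From above, $\chi\le\beta+\delta$. If $\gamma\le1/4$, this is less than $\pi/2$, because $\delta\le x_2/\sqrt2<\pi/4$. If $\gamma>1/4$, then
$$
\sin\delta=\frac{|\im g(x)|}{|g(x)|}\le\frac{x_2|g'(x_1)|}{|g(x)|}\le\frac{|k|}{\cos x_2}\le\frac1{0.67\,c\Lambda_0},
$$
while
$$
c^2\Lambda_0=\frac{\pi(1+s)\Gamma(1+\gamma)}{\Gamma(1-\gamma)\Gamma(\frac12+\gamma)^2}\ge\frac{\pi\cdot1.7\cdot0.885}{\sqrt\pi\cdot1.51}>1.7 .
$$
Hence $\sin\delta<\cos\beta$, and again $\beta+\delta<\pi/2$.

So $\Lambda'<0$ wherever $\Lambda\le1$. Since $\Lambda(0+)=\Lambda_0>1$ and $\Lambda(\infty)=0$, the level $1$ is crossed exactly once. The last assertion of the theorem follows from the results of \cite{ABL} quoted before it.
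\end{proof}

\appendix

\section{Truncation of matrix entries}\label{a:trunc}

\begin{proof}[Proof of Lemma \ref{l:trunc}]
Each entry belongs to $\A$ with probability at most $Cn^{-1-2\delta}$. The expected number of trees with $K$ edges in $\A$ is at most $C_Kn^{1-2\delta K}$, which bounds the components for large $K$. Chernoff's inequality bounds $|S|$. For $\alpha>2$, Lemma \ref{l:conc}(i) gives $\|\Y\|\le2\sqrt n+\eps E$ w.o.p., for every $\eps>0$.

Let $\alpha\le2$. Split $\Y$ into $O(\log n)$ matrices $\Y_x$ holding the entries of modulus in $(x/2,x]$, where $x=1,2,4,\dots$, and let $\Y_1$ hold the smaller entries too. Put $d:=nx^{-\alpha}+\log^2n$. Chernoff's inequality gives $\|\Y_x\|_1\le Cxd$ w.o.p., and Lemma \ref{l:conc}(i) gives $\|\Y_x\|\le Cx\sqrt d$ w.o.p. By the Riesz--Thorin theorem,
$$
\|\Y_x\|_q\le Cxd^{1/q}\le C(n^{1/q}+Q\log^2n).
$$
Hence $\|\Y\|\le\|\Y\|_q\le En^{-\delta/2}$ w.o.p.

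The resolvent estimates are immediate when $\|\Y\|=o(E)$. Passing to subsequences, we are left with $\alpha>2$ and $E=O(\sqrt n)$. Put independent variables at the positions of $\A$ in $\Y$, each with the law of $X_e$ conditioned on $|X_e|\le Q$. This changes $\Y$ by at most $KQ=o(E)$ in norm. The new matrix, still called $\Y$, is independent of $S$. Its entries are independent, symmetric and bounded by $Q$, with variances $1+o(1)$. So we may take $S'$ deterministic, with $|S'|\le2n^{1-\delta}$.

Fix $\lambda\in J$, and define $y(\lambda)>\sqrt n$ by $\lambda=y(\lambda)+n/y(\lambda)$. Let $\B$ be the block of $\Y$ with columns in $S'$ and rows outside $S'$. Let $\M:=(\lambda-\Y^{(S')})^{-1}$, where $\Y^{(S')}$ is the complementary principal submatrix. Then
$$
(\RR_\Y(\lambda)_{S'S'})^{-1}=\Y_{S'S'}-\lambda+\B^T\M\B .
$$
The following estimates hold w.o.p., with $o(1)$ standing for any fixed small constant. Lemma \ref{l:conc}(i) gives $\|\Y_{S'S'}\|=o(\sqrt n)$, $\|\B\|\le C\sqrt n$ and $0\le\M\le Cn^{-1/2}$. Wigner's theorem gives $\Tr\M=(1+o(1))n/y(\lambda)$; its probability bound comes from interlacing and the bounded differences inequality over rows. Apply Lemma \ref{l:conc}(iii) to $\|\M^{1/2}b\|$, for each column $b$ of $\B$. It shows that the diagonal entries of $\B^T\M\B$ equal $(1+o(1))\Tr\M$.

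The off-diagonal part of $\B^T\M\B$ is four times the average of its $U\times(S'\setminus U)$ blocks over all $U\subset S'$. Fix $U$, and condition on $\M$ and on the columns $\B_{S'\setminus U}$. The block equals $\B_U^T\mathbf N$, where $\mathbf N=\M\B_{S'\setminus U}$ has norm $O(1)$ and rank at most $|S'|$. As a sum over the entries of $\B_U$, it has terms of norm $O(Q)$ and variance parameter $O(|S'|)$. By Lemma \ref{l:conc}(ii), its norm is at most $(|S'|^{1/2}+Q)\log^2n=o(\sqrt n)$ w.o.p. By Markov's inequality, w.o.p.\ this fails for at most a fraction $1/n$ of the sets $U$, and their blocks have norm $O(\sqrt n)$.

Thus $\RR_\Y(\lambda)_{S'S'}=-y(\lambda)^{-1}\I+o(1/E)$ for each $\lambda\in J$. The first and second derivatives of the resolvent and of $1/y(\lambda)$ are $O(E^{-2})$ and $O(E^{-3})$. So a finite grid gives uniformity in $\lambda$, as well as convergence of the first derivatives. Since $y'(E)=1/\omega$, this is the second estimate.
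\end{proof}

\section{Auxiliary lemmas}

The first lemma collects \cite[Corollary 3.12]{BvH}, the matrix Bernstein inequality \cite{Tr}, and Talagrand's inequality \cite{Ta}.

\begin{lemma}\label{l:conc}
(i) Let a symmetric $n\times n$ matrix $\Y$ have independent symmetric entries bounded by $B$, with $\sum_k\E Y_{jk}^2\le\sigma^2$ for all $j$. For $0<\eps\le1/2$ and $v>0$,
$$
\Pb(\|\Y\|\ge2(1+\eps)\sigma+v)\le n\exp(-c_\eps v^2/B^2).
$$
(ii) Let $\M_j$ be independent centered matrices of size at most $n\times n$ and norm at most $B$. If $\sum\E\M_j\M_j^T$ and $\sum\E\M_j^T\M_j$ have norm at most $\sigma^2$, then
$$
\Pb\Big(\Big\|\sum\M_j\Big\|\ge v\Big)\le2n\exp\big(-cv^2/(\sigma^2+Bv)\big).
$$
(iii) A convex $L$-Lipschitz function of independent variables bounded by $B$ differs from its median by more than $v$ with probability at most $4\exp(-cv^2/(BL)^2)$. In particular, if it is nonnegative, its median and root mean square differ by $O(BL)$.
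\end{lemma}

\begin{lemma}\label{l:LSY}
Let $L\to\infty$. Let $\V$ be a deterministic diagonal matrix with spectrum in $[-L,L]$. Suppose that every interval $I\subset[-L,L]$ with $|I|\ge L^{1/100}$ contains $(1+o(1))|I|$ of its entries. Then, uniformly in $|a|\le L^{9/10}/2$, the correlation functions of the spectrum of $\V+L^{1/20}\G-a$ converge vaguely to those of $\mathrm{Sine}_1$. Hence the spectrum converges to $\mathrm{Sine}_1$ in distribution.
\end{lemma}

\begin{proof}
Let $N\sim2L$ be the dimension, and let $m$ be the Stieltjes transform of the empirical spectral distribution of $\V/N$. Put $g:=N^{-19/20}$, $G:=N^{-1/10}$ and $t:=L^{1/10}/N$.

Theorem 2.2 of \cite{LSY} assumes that $\|\V\|$ is polynomially bounded, that $c\le\im m(x+i\eta)\le C$ for $|x|\le G$ and $g\le\eta\le10$, and that $gN^\sigma\le t\le N^{-\sigma}G^2$ for some $\sigma>0$. All of this holds here. Its conclusion is that the correlation functions of $\V/N+\sqrt{t/N}\,\G$ at any $|x|\le G/2$ converge to those of the GOE. They are rescaled by the density at $x$ of the free convolution with the semicircle law of variance $t$.

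By \cite{Bi} this density equals $\im\zeta/(\pi t)$, where $|\zeta-x|\le\sqrt t$ and
$$
\im\zeta=\inf\{\eta>0:\ t\im m(\re\zeta+i\eta)\le\eta\}.
$$
Here $\im m(\re\zeta+i\eta)=\pi+o(1)$ for $g\le\eta\le G$, and $\eta^{-1}\im m$ decreases in $\eta$. So the density is $1+o(1)$. Finally, $\mathrm{Sine}_1$ is determined by its correlation functions.
\end{proof}

\end{document}
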